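\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{At least four of $\zeta(5),\zeta(7),\ldots,\zeta(35)$ are irrational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lai and Zhou showed that the list $\zeta(5),\zeta(7),\ldots,\zeta(35)$ of values of the Riemann zeta function contains at least two irrational numbers. We raise two to four. The proof uses determinants of linear forms from which four arbitrary odd zeta values have been eliminated.
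\end{abstract}

\maketitle

\section{Introduction}

The values $\zeta(3),\zeta(5),\zeta(7),\ldots$ of the Riemann zeta function are all expected to be irrational. Ap\'ery \cite{Ap79} proved this for $\zeta(3)$, and Rivoal \cite{Ri00} and Ball and Rivoal \cite{BR01} proved it for infinitely many of them. Stronger asymptotic counts were obtained in \cite{FSZ19,LY20,Fi21,FLSZ26}.

Our subject is the beginning of this sequence. Zudilin \cite{Zu01} showed that one of $\zeta(5),\zeta(7),\zeta(9),\zeta(11)$ is irrational, and Rivoal and Zudilin \cite{RZ20} showed that two of $\zeta(5),\zeta(7),\ldots,\zeta(69)$ are. The latter range was then shortened.

\begin{theorem}[Lai and Zhou \cite{LZ22}]\label{LZ}
At least two of $\zeta(5),\zeta(7),\ldots,\zeta(35)$ are irrational.
\end{theorem}

In 2026, Fauzan \cite{Fa26} proved the irrationality of $\zeta(5)$ by means of Hankel determinants, a tool proposed for such questions in \cite{Zu17}. Davidson \cite{Da26} then showed that each of the lists $\zeta(7),\zeta(9),\zeta(11),\zeta(13)$ and $\zeta(15),\zeta(17),\ldots,\zeta(41)$ contains an irrational number. Counting from $\zeta(5)$, these results give two irrational values up to $\zeta(13)$ and three up to $\zeta(41)$. In the range of Theorem \ref{LZ} they still give only two. We prove the following.

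\begin{theorem}\label{main}
At least five of $\zeta(3),\zeta(5),\ldots,\zeta(35)$ are irrational. In particular, at least four of $\zeta(5),\zeta(7),\ldots,\zeta(35)$ are irrational.
\end{theorem}

It follows that three of $\zeta(7),\zeta(9),\ldots,\zeta(35)$ are irrational, to be compared with two of $\zeta(7),\zeta(9),\ldots,\zeta(41)$ in \cite[Theorem 6.1]{Da26}. The proof uses no earlier irrationality result.

We remove unwanted zeta values by the elimination technique of Zudilin \cite{Zu18} and Sprang \cite{Sp18}, developed in \cite{FSZ19,LY20,LZ22}: a rational function is summed over several shifts of $\Z$ with suitable weights. Fischler, Lai, Sprang and Zudilin \cite{FLSZ26} combined this technique with Hankel determinants, using a single vector of weights. Here we use a three-dimensional space of weights and allow polynomial coefficients. The rational roots that the method requires are imposed on the weights instead of the rational function, so that their cost is shared among three polynomials. Our $p$-adic estimates group the poles by residue classes and use rank restrictions, as in \cite{Fa26,La26,Da26}. Non-vanishing comes from a difference equation, as in \cite{FLSZ26,Da26}; we exploit it through an analogue of Shidlovsky's lemma.

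Section 2 constructs a non-zero rational determinant, and Section 3 bounds its $p$-adic orders. Section 4 bounds its size and proves Theorem \ref{main}. The two constants needed there are evaluated from closed formulas in Section 5.

\section{Rational Functions and Linear Forms}

Suppose that Theorem \ref{main} is false. Fix a set $T\subset\{3,5,\ldots,35\}$ of four elements such that $\zeta(i)\in\Q$ for every $i$ in
\[ T'=\{3,5,\ldots,35\}\setminus T. \]
Write $d(x)$ for the denominator of $x\in\Q$, and put
\[ \cD=\{1,2,3,4,5,6,8\},\qquad \cZ=\{x\in\Q: d(x)\in\cD\}. \]
The set $\cZ$ is symmetric and $1$-periodic, with $16$ points per period. With Jordan's totient $J_i(d)=d^i\prod_{p\mid d}(1-p^{-i})$, we have
\begin{equation}\label{jordan}
\sum_{x>0,\ d(x)=d}x^{-i}=J_i(d)\zeta(i)\qquad(i\ge2).
\end{equation}
For a vector $W=(W_d)_{d\in\cD}$ let $W^{[i]}=\sum_{d\in\cD}J_i(d)W_d$. Our space of weights is
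\[ H=\{W\in\Q^{\cD}: W^{[i]}=0\text{ for all }i\in T\}. \]

\begin{lemma}\label{weights}
We have $\dim H=3$. The linear form $W_2$ is non-zero on $H$, and each of the pairs $(W_4,W_8)$, $(W_3,W_6)$, $(W_5,W_8)$, $(W_1,W^{[37]})$ is linearly independent on $H$.
\end{lemma}

\begin{proof}
Make the invertible substitution $W_d=\sum_{b\in\cD,\,d\mid b}v_b$, under which $W^{[i]}=\sum_bb^iv_b$. By Descartes' rule, a non-zero polynomial with $r$ terms has fewer than $r$ positive roots. Hence the four equations defining $H$ are independent. A form $\sum_bc_bv_b$ vanishes on $H$ exactly when $c_b=P(b)$ for all $b\in\cD$, where $P$ is some linear combination of the $x^i$, $i\in T$.

For a combination of one of the first three pairs, $P$ has five positive roots, so $P=0$. For $\alpha W_1+\beta W^{[37]}$, the polynomial $\alpha+\beta x^{37}-P$ has seven positive roots, so $\alpha=\beta=0$. For $W_2$, the polynomial $P-1/2$ would change sign five times on $[1,6]$, which is impossible.
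\end{proof}

Let $n$ be a large multiple of $15$. Define
\[ R_n(t)=\prod_{k=-n}^{n}(t-k)^{-e_k},\qquad
e_k=\begin{cases}38,&|k|\le 14n/15,\\ 18,&14n/15<|k|\le n,\end{cases} \]
so that $\deg R_n=-220n/3-38$. Let $V_n$ be the space of polynomials $W(t)=(W_d(t))_{d\in\cD}$ of degree less than $26n$ with coefficients in $H$. Its dimension is $78n$. Put
\[ \cZ_n=\{x\in\cZ:|x|\le n\}\cup\{x\in\Z:n<|x|\le 4n/3\}. \]
We call the following $110n/3+3$ linear forms on $V_n$ the \emph{conditions}:
\begin{equation}\label{conditions}
W_{d(x)}(x)\quad(x\in\cZ_n),\qquad W^{[37]}(k),\quad (W^{[37]})'(k)\quad(k\in\Z,\ |k|\le n).
\end{equation}
Each condition is attached to a point $x$ or $k$. For a polynomial $Q$ of degree at most $47n$, define the convergent series
\[ S_n(W,Q)=\sum_{x\in\cZ\setminus\cZ_n}\sgn(x)\,W_{d(x)}(x)Q(x)R_n(x). \]

\begin{lemma}\label{forms}
For fixed $Q$, the linear form $S_n(\cdot,Q)$ differs by a real linear combination of the conditions from the form
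\[ W\longmapsto\sum_{k=-n}^{n}\Res_{t=k}R_n(t)Q(t)F_k(t), \]
where
\begin{equation}\label{Fk}
F_k(t)=\sum_{\substack{x\in\cZ,\ |x|\le n\\ x\ne k}}\sgn(x-k)\frac{W_{d(x)}(t)}{t-x}+2\sum_{i\in T'}\zeta(i)(t-k)^{i-1}W^{[i]}(t)\in\Q(t).
\end{equation}
\end{lemma}

\begin{proof}
Modulo the conditions we may sum over all $x\in\cZ$ with $|x|>n$. Write $W_dQR_n=\sum_{i,k}a_{d,i,k}(t-k)^{-i}$. By \eqref{jordan}, for $i\ge2$,
\[ \sum_{\substack{|x|>n\\ d(x)=d}}\frac{\sgn(x)}{(x-k)^i}=\bigl(1-(-1)^i\bigr)J_i(d)\zeta(i)-\sum_{\substack{|x|\le n,\ x\neq k\\ d(x)=d}}\frac{\sgn(x-k)}{(x-k)^i}. \]
For $i=1$, truncate the left side at $|x|\le Y$. The first term on the right is then replaced by a quantity independent of $k$, up to $o(1)$ as $Y\to\infty$. It cancels, because $\deg W_dQR_n\le-2$ gives $\sum_ka_{d,1,k}=0$. Moreover,
\[ \sum_i\frac{a_{d,i,k}}{(x-k)^i}=\Res_{t=k}\frac{W_dQR_n}{x-t},\qquad \sum_dJ_i(d)a_{d,i,k}=\Res_{t=k}\,(t-k)^{i-1}W^{[i]}QR_n. \]
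The last residue is zero for $i\in T$. For $i=37$ it is a combination of $W^{[37]}(k)$ and $(W^{[37]})'(k)$, since $e_k\le38$. The remaining terms give \eqref{Fk}.
\end{proof}

\begin{lemma}\label{nonvanishing}
There is an absolute positive integer $c$ such that, for all large $n$, the conditions and the forms $S_n(\cdot,t^j)$ with $0\le j<124n/3+c$ span the dual of $V_n\otimes\mathbb{R}$.
\end{lemma}

\begin{proof}
Suppose that all these forms vanish at some $W\ne0$. In this proof the constants in $O(1)$ do not depend on $c$. Put
\[ \psi_d(t)=\sum_{|x|>n,\ d(x)=d}\Bigl(\frac{\sgn(x)}{x-t}-\frac1{|x|}\Bigr),\qquad \Psi=\sum_{d\in\cD}W_d\psi_d. \]
Partial fractions give $S_n(W,Q)=\sum_{|k|\le n}\Res_{t=k}R_nQ\Psi$. Let $B$ be the polynomial of degree less than $-\deg R_n$ such that $\Psi-B$ vanishes to order at least $e_k$ at each pole $k$ of $R_n$. The residues of $t^jBR_n$ have sum zero for $j<124n/3+c$. Therefore $\deg B\le32n+37-c$.

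Write $W=\sum_{s=1}^{\rho}P_s(t)h_s$, where $1\le\rho\le3$, the polynomials $P_s$ are linearly independent, and so are the vectors $h_s\in H\otimes\mathbb R$. Then $\Psi=\sum_sP_s\phi_s$ with $\phi_s=\sum_dh_{s,d}\psi_d$. Consider the determinant
\[ \Omega(t)=\det\bigl(P_1(t+i),\ldots,P_\rho(t+i),(\Psi-B)(t+i)\bigr)_{0\le i\le\rho}. \]
The difference $\psi_d(t+1)-\psi_d(t)$ is the sum of $1/(x-t)$ over the points of denominator $d$ in $[-n-1,-n)\cup(n-1,n]$. Subtract $\phi_s(t)$ times the $s$th column from the last one, for each $s$. The last column becomes rational, of degree at most $32n+37-c$, with $O(1)$ simple poles. Thus $\Omega$ is a rational function, and if $\Omega\neq0$ it has at most
\begin{equation}\label{zeros}
(26\rho+32)n-c+O(1)
\end{equation}
zeros, counted with multiplicity.

The original last column supplies $220n/3-O(1)$ zeros at integers, which exceeds \eqref{zeros} if $\rho=1$. Next, a non-zero polynomial $W_d$ is a non-trivial combination of the $P_s$, so it forces $\Omega$ to vanish at all but $O(1)$ of the points of $\cZ_n$ with denominator $d$. If $\rho=2$, Lemma \ref{weights} shows that one of $W_5,W_8$ and one of $W_3,W_6$ are non-zero. This adds $12n-O(1)$ zeros, and $220/3+12>84$. If $\rho=3$, every $W_d$ is non-zero, and we may take $P_1=W_1$ and $P_2=W^{[37]}$. The conditions then add $110n/3-O(1)$ zeros, for a total of $110n-O(1)$. Hence $\Omega=0$ in every case, provided $c$ is large enough.

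Since the $P_s$ are linearly independent polynomials, $\det(P_s(t+i))_{1\le i,s\le\rho}\ne0$. So there are functions $u_s$, with $u_s-\phi_s$ rational, such that
\[ (\Psi-B)(t+i)=\sum_su_s(t)P_s(t+i)\qquad(0\le i\le\rho). \]
Replacing $t$ by $t+1$ and comparing, we get $\sum_s(u_s(t+1)-u_s(t))P_s(t+i)=0$ for $1\le i\le\rho$. Thus each $u_s$ is $1$-periodic. But its residue at $x\in\cZ$ is $-\sgn(x)h_{s,d(x)}$ when $|x|$ is large. Periodicity forces $h_s=0$, a contradiction.
\end{proof}

Fix a basis $h_1,h_2,h_3$ of $H$ consisting of integer vectors. Choose a maximal independent set of conditions, and complete it to a basis of the dual space by forms $S_n(\cdot,t^j)$ from Lemma \ref{nonvanishing}. Let $\Delta_n$ be the determinant whose columns are these forms, evaluated on the basis $t^bh_s$ of $V_n$.

Exactly $c+3$ of the available forms are omitted. In particular, the number of columns $S_n(\cdot,t^j)$ is
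\[ N=124n/3+O(1). \]
Adding any condition to one of these $N$ columns leaves $\Delta_n$ unchanged. By Lemma \ref{forms},
\begin{equation}\label{rational}
\Delta_n\in\Q\setminus\{0\}.
\end{equation}
A different basis of $H$ multiplies $\Delta_n$ by the $26n$th power of a fixed rational number.

\section{Arithmetic of Determinants}

We first treat the small primes. Put
\[ A=\frac12\Bigl(\frac{3\cdot26^2}{2}+\frac12\Bigl(\frac{124}{3}\Bigr)^2-\frac{124}{3}\cdot\frac{220}{3}\Bigr)=-\frac{5233}{9}, \]
and let $b_2=584$, $b_3=138$, $b_5=105$, and $b_p=0$ for $p>5$.

\begin{lemma}\label{small}
Uniformly for primes $p\le n$,
\[ \ord_p\Delta_n\ge2n^2\Bigl(\frac{A}{p-1}-b_p\Bigr)-O\Bigl(\frac{n\log n}{\log p}\Bigr). \]
\end{lemma}

\begin{proof}
Put $\ell=\log n/\log p$. By Newton's formula, a derivative of bounded order at an integer of a polynomial of degree $O(n)$ is a combination of its values at integers, with coefficients of $p$-adic order at least $-O(\ell)$. By Legendre's formula, the coefficients of the polar parts of $R_n$ have order at least $-\frac{220n}{3(p-1)}-O(\ell)$. So Lemma \ref{forms} lets us replace $S_n(W,Q)$ by a combination of products $W_d(z)Q(z')$, with $z,z'\in\Z$, whose coefficients satisfy this last bound.

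Expand $\Delta_n$ by multilinearity, and then along the three blocks of rows belonging to $h_1,h_2,h_3$. Each term is an integer multiple of a product of the following factors: $N$ of the above coefficients; $O(n)$ coefficients of order at least $-O(\ell)$, from the derivatives in \eqref{conditions}; a Vandermonde determinant in $N$ integers; and three Vandermonde determinants in $26n$ points each. The non-integral points in these three blocks are the non-integral points of $\cZ_n$, up to $O(1)$ omissions.

A Vandermonde determinant in $r=O(n)$ points of one coset of $\Z_p$ has order at least $\sum_{j<r}\ord_pj!=\frac{r^2}{2(p-1)}-O(n\ell)$. This proves the lemma for $p>5$. For $p\le5$, each pair of points in the same block whose difference has order $-j<0$ lowers the bound by $j+1/(p-1)$. We count this loss, measuring sizes in units of $n$. The basis of $H$ may be chosen separately for each of these primes, at a cost $O(n)$.

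For $p=5$, arrange that $W_5$ vanishes on $h_2$ and $h_3$. All points of denominator $5$ then lie in the first block, which has cosets of sizes $18,2,2,2,2$. The loss is $\frac54(18\cdot8+6\cdot4)=210$.

For $p=3$, Lemma \ref{weights} allows us to put the points of denominator $3$ in the first block and those of denominator $6$ in the second. Both blocks have cosets of sizes $22,2,2$. The loss is $2\cdot\frac32(22\cdot4+4)=276$.

For $p=2$, put the points of denominator $8$ in the first block and those of denominator $4$ in the second. The pairs involving these points lose
\[ (4\cdot8\cdot18+3\cdot16+2\cdot8)+(3\cdot4\cdot22+2\cdot4)=912. \]
Let the points of denominators $2$ and $6$ be divided among the blocks in amounts $u_1+u_2+u_3=6$. The remaining loss is
\[ 2\bigl(u_1(18-u_1)+u_2(22-u_2)+u_3(26-u_3)\bigr)\le256, \]
with equality at $(0,2,4)$. The three totals $210$, $276$ and $1168$ are the numbers $2b_p$.
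\end{proof}

Now fix $\varepsilon>0$, and let $p>\varepsilon n$ with $n$ large. In \eqref{Fk}, replace $W_{d(x)}(t)$ by $W_{d(x)}(t)-W_{d(x)}(x)$ whenever $x\equiv k\pmod p$. This alters our forms only by conditions. For $a\in\Z$, define with the modified $F_k$ the linear form
\[ S_{n,a}(Q):\ W\longmapsto\sum_{k\equiv a\ (\mathrm{mod}\ p)}\Res_{t=k}R_nQF_k. \]
For the residue class of $a$, let $m$ be the number of poles of $R_n$, let $E$ be the sum of their orders, and let $X$ be the number of chosen conditions attached to points of the class.

The order of an exterior product of linear forms will mean the least $p$-adic order of a maximal minor on the basis $t^bh_s$. It is superadditive, and the basis $(t-a)^bh_s$ gives the same value. With $z_+=\max(z,0)$, put
\[ f(r)=\sum_{i=0}^{r-1}\Bigl\lfloor\frac i3\Bigr\rfloor=\sum_{j\ge1}(r-3j)_+\ge\frac{r^2}{6}-\frac r2. \]

\begin{lemma}\label{local}
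Let $v$ be the order of the exterior product of these $X$ conditions and any $r$ of the forms $S_{n,a}(t^j)$.
\begin{enumerate}
\item[(i)] We always have $v\ge f(X+r)-m+\binom r2-rE$.
\item[(ii)] If $m\le1$, then $v\ge(f(X)-m)_+$.
\item[(iii)] If $m=2$ and the poles have orders $e\le e'$, then
\[ v\ge f(X)-m-ee'+\tfrac13l(X-3-l) \]
for $l=12$. If $E\ge56$, this also holds for $l=18$.
\end{enumerate}
\end{lemma}

\begin{proof}
By multilinearity we may use the polynomials $(t-a)^j$, with $r$ distinct exponents $j$. Say that a form has \emph{defect} $u$ if its value on $(t-a)^bh_s$ has order at least $b-u$ for all $b$ and $s$. The exterior product of $q$ forms has order at least $f(q)$ minus the sum of their defects. The conditions are $p$-integral. They have defect $0$, except for at most $m$ derivatives, which have defect $1$.

Let $W=(t-a)^bh_s$ and $k\equiv a\pmod p$. Then $F_k\in\Z_p[[t-a]]$, and the coefficient of $(t-a)^i$ has order at least $b-1-i$. Distinct poles in the class differ by $p$ times a unit, so the substitution $t=a+pz$ gives
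\begin{equation}\label{residue}
\ord_p\Res_{t=k}\,(t-a)^iR_n(t)\ge i+1-E.
\end{equation}
Hence $S_{n,a}((t-a)^j)$ has defect $E-j$, which proves (i).

On the class of $a$, the function $R_n$ is an integral power series divided by a monic polynomial with all its roots in the class. Division with remainder shows that
\begin{equation}\label{total}
\sum_{k\equiv a\ (\mathrm{mod}\ p)}\Res_{t=k}FR_n\in\Z_p\qquad\text{for all }F\in\Z_p[[t-a]].
\end{equation}
If $m\le1$, the forms $S_{n,a}(t^j)$ are therefore integral, and (ii) follows.

For (iii), let the poles be $k,k'$, of orders $e,e'$, and take $a=k$. Write $F_k-F_{k'}=\sum_ig_i(W)(t-k)^i$. Each form $g_i$ is integral and has defect $i+1$. By \eqref{total} applied to $(t-k)^jF_{k'}$,
\[ S_{n,a}\bigl((t-k)^j\bigr)=(\text{an integral form})+\sum_{i<e}g_i\Res_{t=k}\,(t-k)^{i+j}R_n. \]
In the expanded exterior product, a non-zero term contains $q\le e$ distinct forms $g_i$. Put $q'=\min(q,l)$. Use the defects of the conditions and of the $q'$ forms $g_i$ with the smallest indices, and use integrality for all other forms. By \eqref{residue}, the term has order at least
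\[ f(X+q')-m-q(E-q)-\tfrac12q'(q'+1). \]
For $q<l$, this expression changes by $\lfloor(X+q)/3\rfloor+q-E$ when $q$ increases by $1$. A class with two poles has at most $45$ conditions at non-integers and $8$ at integers, so $X\le53$. Also $E\ge36$. The change is thus negative for the stated values of $l$, and we may assume $q\ge l$. Finally, $q(E-q)\le ee'$, and since $3\mid l$,
\[ f(X+l)-\tfrac12l(l+1)=f(X)+\tfrac13l(X-3-l).\qedhere \]
\end{proof}

To sum over the classes, let $\cdots\le\theta_0\le\theta_1\le\cdots$ list $\cZ$ with each integer repeated three times. Thus $\theta_{i+18}=\theta_i+1$, and
\begin{equation}\label{theta}
120(\theta_1,\ldots,\theta_{18})=(15,20,24,30,40,45,48,60,72,75,80,90,96,100,105,120,120,120).
\end{equation}
For $z>0$ let $h(z)=\#\{i\ge1:\theta_i\le z\}$, and extend $\delta(z)=h(z)+3/2-18z$ to a $1$-periodic function on $\mathbb R$. For $y>0$ and $0\le\alpha<1$ put $m_x=\#\{j\in\Z:|1-(\alpha+j)y|\le x\}$ and
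\begin{equation}\label{model}
\begin{gathered}
m=m_1,\qquad E=18m_1+20m_{14/15},\\
X_0=\frac{36}{y}+\delta(\alpha)+\delta\Bigl(\frac2y-\alpha\Bigr),\qquad X=X_0+m_{4/3}-m_1.
\end{gathered}
\end{equation}
The conditions in the class of $a$ at points of $[-n,n]$ correspond to the numbers $a+p\theta_i$ in that interval. So for $y=p/n$ and $\alpha=\{(n-a)/p\}$, the formulas \eqref{model} give the data $m,E,X$ of the class. There are $O_\varepsilon(1)$ exceptional classes, caused by endpoints and omitted conditions, and there the error is $O(1)$.

Let $\tau=1+6/y$ for $y\le3/4$, and $\tau=0$ otherwise. Define
\[ \nu(y,\alpha)=\begin{cases}
\dfrac{X^2}6-\dfrac X2-m-\dfrac38\Bigl(E+1-\dfrac X3-\tau\Bigr)^2+10(E-X-17)\mathbf 1_{m=2,\ y>3/4},&y\le1,\\[8pt]
(f(X)-m)_++(4X-60-ee')\mathbf 1_{m=2},&y>1,
\end{cases} \]
where $e,e'$ are the two pole orders when $m=2$, and
\[ \varphi(y)=\frac y2\int_0^1\nu(y,\alpha)\dd\alpha-\frac{62}{3}\tau. \]

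\begin{lemma}\label{large}
For primes $p>\varepsilon n$ we have $\ord_p\Delta_n\ge2n\varphi(p/n)-O_\varepsilon(1)$. For $p>2n$ we have $\ord_p\Delta_n\ge0$.
\end{lemma}

\begin{proof}
Replace each of the $N$ columns $S_n(\cdot,t^j)$ by $\sum_{a\bmod p}S_{n,a}(t^j)$, expand, and group the factors of each term by classes. The numbers $r$ of Lemma \ref{local} have sum $N$. It suffices to show that $v+\tau r\ge\nu$ in each class, with $\nu$ computed from the data of the class, because the sum of $\nu$ over all classes is $p\int_0^1\nu\dd\alpha+O_\varepsilon(1)$.

For $y>1$, use (ii), and (iii) with $l=12$. Part (ii) also gives the assertion for $p>2n$. For $y\le1$, part (i) gives
\[ v+\tau r\ge\frac{X^2}6-\frac X2-m+\frac23r^2-rz,\qquad z=E+1-\frac X3-\tau, \]
and $\frac23r^2-rz\ge-\frac38z^2$. It remains to treat $3/4<y\le1$ with $m=2$. Here $(E,ee')$ is $(76,1444)$ or $(56,684)$. Apply (iii) with $l=18$. Since $\frac38z^2\ge48z-1536$, in both cases
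\[ -ee'+6(X-21)\ge-\tfrac38z^2+10(E-X-17).\qedhere \]
\end{proof}

\section{Asymptotics and Proof of Theorem \ref{main}}

The function $\varphi$ is piecewise continuous and vanishes for large $y$. Formula \eqref{phi} below shows that $\varphi(y)-A/y$ is bounded on $(0,1]$. With Euler's constant $\gamma$, put
\[ C_1=-\gamma A-\sum_{p\le5}b_p\log p+\int_0^1\Bigl(\varphi(y)-\frac Ay\Bigr)\dd y+\int_1^\infty\varphi(y)\dd y. \]

\begin{lemma}\label{lower}
We have $\log|\Delta_n|\ge2n^2\bigl(A\log n+C_1+o(1)\bigr)$.
\end{lemma}

\begin{proof}
By \eqref{rational}, $\log|\Delta_n|=\sum_p\ord_p(\Delta_n)\log p$. For $p\le\varepsilon n$, use Lemma \ref{small} and $\sum_{p\le x}\frac{\log p}{p-1}=\log x-\gamma+o(1)$. The error terms contribute $O(\varepsilon n^2)$. By Lemma \ref{large} and the prime number theorem, the other primes contribute at least $2n^2\int_\varepsilon^\infty\varphi+o(n^2)$. Now let $\varepsilon\to0$.
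\end{proof}

For the upper bound we use logarithmic potentials. Our test measure is modelled on the constrained equilibrium measures of \cite{DS97}, but no extremal property is needed. For signed measures write
\[ U^\eta(z)=\int\log|z-t|\dd\eta(t),\qquad I(\eta,\eta')=\int U^\eta\dd\eta',\qquad I(\eta)=I(\eta,\eta). \]
Let $\chi_x$ be Lebesgue measure on $[-x,x]$. After scaling by $1/n$, the poles, the conditions, and the summation points in $[-5n/3,5n/3]$ have the respective distributions
\[ \mu_P=20\chi_{14/15}+18\chi_1,\qquad\mu_C=17\chi_1+\chi_{4/3},\qquad\mu_Z=16\chi_{5/3}-15\chi_1-\chi_{4/3}. \]
Put
\begin{align*}
\lambda&=\mu_P-\tfrac13\mu_C=20\chi_{14/15}+\tfrac{37}3\chi_1-\tfrac13\chi_{4/3},\\
\lambda'&=\lambda-\tfrac43\mu_Z=20\chi_{14/15}+\tfrac{97}3\chi_1+\chi_{4/3}-\tfrac{64}3\chi_{5/3}.
\end{align*}
The mass of $\lambda$ is $550/9$. For $|x|\le5/3$ let $w(x)=\sqrt{25/9-x^2}$ and $\beta_x=\arcsin(3x/5)$. On $|t|\ge5/3$ we use the coordinate $u=\sqrt{t^2-25/9}$.

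Sweep $\lambda'$ onto $|t|\ge5/3$, replacing the unit mass at $x$ by the symmetric probability measure with density $\frac2\pi w(x)/(w(x)^2+u^2)$ in $u>0$. Add $\frac43\mu_Z$ and call the result $\xi$. By Poisson's formula, $U^\xi=U^\lambda+G$ on $\mathbb R$, where $G(x)=0$ for $|x|\ge5/3$ and otherwise
\[ G(x)=\int_0^{5/3}\log\Bigl|\frac{w(x)+w(t)}{w(x)-w(t)}\Bigr|\dd\lambda'(t). \]

Let $\omega_b$ be the symmetric probability measure with density $\frac2\pi(b^2-u^2)^{-1/2}$ in $0<u<b$. Its potential equals $\log(b/2)$ on its support, is at least this value everywhere, and equals $\log(b/2)+\operatorname{arsinh}(w(x)/b)$ for $|x|\le5/3$. Put $\omega=\int_{14}^\infty14b^{-2}\omega_b\dd b$ and $c_0=1+\log7$. Then
\[ U^\omega=c_0+g,\qquad g\ge0,\qquad g(x)\le\frac{w(x)}{28}\ \ \bigl(|x|\le\tfrac53\bigr),\qquad I(\omega)=c_0+\frac12, \]
where the last equality follows from $I(\omega_b,\omega_{b'})=\log(\max(b,b')/2)$. The test measure is
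\[ \mu=\tfrac34(\xi-6\omega). \]
It has mass $124/3$, and its potential is uniformly continuous on $\mathbb C$.

\begin{lemma}\label{signs}
We have $G\ge6g$ on $[-5/3,5/3]$, and $\int g\dd\lambda'\le\frac1{28}\int w\dd\lambda'$.
\end{lemma}

\begin{proof}
For $0\le x,z\le5/3$ put
\[ L_+=\log\frac{\cos\frac12(\beta_x-\beta_z)}{\sin\frac12(\beta_x+\beta_z)},\qquad L_-=\log\frac{|\sin\frac12(\beta_x-\beta_z)|}{\cos\frac12(\beta_x+\beta_z)}. \]
Differentiation in $z$ verifies that
\begin{equation}\label{green}
\int_0^z\log\Bigl|\frac{w(x)+w(t)}{w(x)-w(t)}\Bigr|\dd t=(x+z)L_++(x-z)L_-+2w(x)\beta_z.
\end{equation}
The sum of the first two terms vanishes at $z=0$ and at $z=5/3$. Its derivative in $z$ is $\log|(1+r)/(1-r)|-2/r$ with $r=w(z)/w(x)$. This is positive for $r>1$ and increasing on $0<r<1$. So the sum first increases and then decreases as $z$ grows, and it is non-negative. Hence $G\ge2B_1w$, where
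\[ B_1=20\beta_{14/15}+\tfrac{97}3\beta_1+\beta_{4/3}-\tfrac{32}3\pi=0.1112\ldots>\tfrac3{28}. \]
This proves the first assertion.

The function $1/28-g/w$ is non-negative and increases with $w$. The measure $\lambda'$ is positive on $|x|<1$ and negative on $1<|x|<5/3$. Therefore $\int(w/28-g)\dd\lambda'\ge(1/28-g(1)/w(1))\int w\dd\lambda'$. The last integral is positive by \eqref{values} below.
\end{proof}

\begin{lemma}\label{upper}
We have $\log|\Delta_n|\le2n^2\bigl(A\log n+C_2+o(1)\bigr)$, where
\[ C_2=\frac{I(\mu_C)}{12}-\frac3{16}\Bigl(I(\lambda)+\int G\dd\lambda'\Bigr)+\frac9{112}\int w\dd\lambda'+\frac{27}4\Bigl(\log7+\frac12\Bigr). \]
\end{lemma}

\begin{proof}
A signed measure $\eta$ of mass zero, with finite energy and finite logarithmic moment, satisfies $I(\eta)\le0$. (See \cite[Lemma I.1.8]{ST97}; unbounded support is handled by truncation.) Let $z_1,\ldots,z_r\in\mathbb C$ with $r=O(n)$, and let $\eta$ have mass $r/n$ and a uniformly continuous potential. Spread mass $1/n$ on the circle of radius $1/n$ about each $z_i/n$, and apply the inequality to the difference between this measure and $\eta$. By subharmonicity,
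\begin{equation}\label{energy}
\sum_{i<j}\log|z_i-z_j|\le\binom r2\log n+n\sum_iU^\eta(z_i/n)-\frac{n^2}2I(\eta)+o(n^2),
\end{equation}
uniformly in the points.

Insert the series defining $S_n$ into $\Delta_n$. The Cauchy--Binet formula gives a sum over the $N$-element subsets $\{x_1,\ldots,x_N\}$ of $\cZ\setminus\cZ_n$. Up to sign, each term has three factors.

The first is $\prod_iR_n(x_i)$. Comparing sums with integrals gives
\[ |R_n(x)|\le n^{-220n/3}\exp\bigl(-nU^{\mu_P}(x/n)\bigr)|x|^{O(1)}. \]

The second is $\det(x_i^j)$, where $j$ runs through an initial segment with $O(1)$ omissions. It equals the Vandermonde determinant times a determinant of bounded size in the elementary symmetric functions of the $x_i$. The latter is at most $\prod_i|x_i|^{O(1)}$ in absolute value. To the former we apply \eqref{energy} with $\eta=(1+O(1/n))\mu$.

The third is the determinant of the chosen conditions and the forms $W_{d(x_i)}(x_i)$. Write the derivatives in \eqref{conditions} as Cauchy integrals over circles of radius $1$, and expand along the three blocks of rows. We obtain $e^{O(n)}$ products of three Vandermonde determinants of size $26n$, with coefficients $e^{O(n)}$. To each of these Vandermonde determinants we apply \eqref{energy} with $\eta=(\mu_C+\mu)/3$.

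Since $\frac43U^\mu-U^\lambda=G-6g-6c_0$, the whole term is at most
\[ \exp\Bigl(2An^2\log n+n^2\bigl(\tfrac16I(\mu_C)-\tfrac23I(\mu)-248c_0+o(1)\bigr)\Bigr)\prod_{i=1}^N|x_i|^{O(1)}e^{n(G-6g)(x_i/n)} \]
in absolute value. The sum of the last product over all subsets is at most
\[ \prod_{x\in\cZ\setminus\cZ_n}\bigl(1+|x|^{O(1)}e^{n(G-6g)(x/n)}\bigr)=\exp\Bigl(n^2\int(G-6g)\dd\mu_Z+o(n^2)\Bigr). \]
Here we used Lemma \ref{signs} for $|x|\le5n/3$. The other factors contribute $e^{O(n\log n)}$, because there $G=0$, $g\ge0$ and $g(z)=\log|z|+O(1)$.

Finally, $U^\xi=U^\lambda+G$ gives
\[ I(\xi)=I(\lambda)+\int G\dd\lambda'+\frac83\int G\dd\mu_Z,\qquad I(\xi,\omega)=\frac{550}9c_0+\int g\dd\lambda'+\frac43\int g\dd\mu_Z. \]
Substitute these into $\frac23I(\mu)=\frac38\bigl(I(\xi)-12I(\xi,\omega)+36I(\omega)\bigr)$. The integrals against $\mu_Z$ cancel, and the coefficient of $n^2$ becomes
\[ \frac16I(\mu_C)-\frac38\Bigl(I(\lambda)+\int G\dd\lambda'\Bigr)+\frac92\int g\dd\lambda'+\frac{27}2\Bigl(c_0-\frac12\Bigr). \]
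By Lemma \ref{signs}, this is at most $2C_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the theorem were false, Lemmas \ref{lower} and \ref{upper} would give $C_1\le C_2$. However, Section \ref{computation} shows that
\[ C_1>-545.39>-547.66>C_2.\qedhere \]
\end{proof}

\begin{remark}
The ideal strengthening of Theorem \ref{LZ} would replace $35$ by $7$, that is, it would prove $\zeta(7)$ irrational. We do not obtain this. Theorem \ref{main} increases the number of irrational values in the range, but it identifies no new one, and it does not shorten Davidson's list $\zeta(7),\zeta(9),\zeta(11),\zeta(13)$.
\end{remark}

\section{Computational Aspect}\label{computation}

We reduce both constants to elementary expressions, using three auxiliary functions. The first is
\[ \Lambda(x,z)=\tfrac12I(\chi_x,\chi_z)=\tfrac12(x+z)^2\log(x+z)-\tfrac12(x-z)^2\log|x-z|-3xz. \]
The second is $\Gamma(x,z)=\frac12(x+z)^2L_++\frac12(x-z)^2L_-$, which vanishes if $x$ or $z$ equals $5/3$. Differentiation shows that the integral of \eqref{green} in its first variable, from $0$ to $x$, is
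\begin{equation}\label{green2}
\Gamma(x,z)+xw(x)\beta_z+zw(z)\beta_x+\tfrac{25}9\beta_x\beta_z.
\end{equation}

For the third, take means and covariances with respect to $\alpha\in[0,1)$. Let $\overline B_1,\overline B_2$ be the periodic Bernoulli functions. With $\vartheta=\alpha-1/y$ we have $m_x=2x/y-\overline B_1(x/y-\vartheta)-\overline B_1(x/y+\vartheta)$ almost everywhere. Hence $\Cov(m_x,m_z)=\overline B_2((x-z)/y)-\overline B_2((x+z)/y)$, and
\[ K(x,z):=\int_0^1\frac y2\Cov(m_x,m_z)\dd y=\frac{\kappa(|x-z|)-\kappa(x+z)}2. \]
Here, with $j=\lfloor s\rfloor$,
\[ \kappa(s)=\int_0^1y\overline B_2(s/y)\dd y=s^2\Bigl(\sum_{i=1}^j\frac1i+\frac32-\gamma-\log s\Bigr)-(2j+1)s+\frac{j(j+1)}2+\frac1{12}. \]
The values we need are the following, with errors below $2\cdot10^{-6}$.
\[ \begin{array}{c|rrr}
(x,z)&\Lambda&\Gamma&K\\ \hline
(14/15,\,14/15)&-1.525918&1.010173&0.037498\\
(14/15,\,1)&-1.561925&1.009126&0.013323\\
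(14/15,\,4/3)&-1.557882&0.801213&-0.007923\\
(1,\,1)&-1.613706&1.021651&0.040726\\
(1,\,4/3)&-1.632433&0.826539&-0.009857\\
(4/3,\,4/3)&-1.845940&0.793399&
\end{array} \]

\subsection*{The constant $C_2$}
We have $\beta_{14/15}\approx0.5943858$, $\beta_1\approx0.6435011$ and $\beta_{4/3}\approx0.9272952$, so $B_1\approx0.111225$. Put
\[ B_2=20\cdot\tfrac{14}{15}w(\tfrac{14}{15})+\tfrac{97}3w(1)+\tfrac43w(\tfrac43)=\tfrac{56}{45}\sqrt{429}+\tfrac{400}9\approx70.21977. \]
The quadratic form $\Gamma$ takes the value $2863.576$, approximately, on the coefficients $(20,97/3,1)$ of $\lambda'$. From the table and \eqref{green2} we obtain, with errors below $0.01$,
\begin{equation}\label{values}
\begin{gathered}
\tfrac12I(\mu_C)\approx-523.710,\qquad\tfrac12I(\lambda)\approx-1592.391,\qquad\int w\dd\lambda'=B_2+\tfrac{25}9B_1\approx70.529,\\
\tfrac12\int G\dd\lambda'\approx2863.576+2B_1B_2+\tfrac{25}9B_1^2\approx2879.231.
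\end{gathered}
\end{equation}
The four terms of $C_2$ are approximately $-87.285$, $-482.565$, $5.667$ and $16.510$. Hence $C_2<-547.66$.

\subsection*{The constant $C_1$: the range $y\le1$}
Put $\delta_1(z)=\int_0^z\delta$. This function is $1$-periodic and even, and $\delta_1''=-18$ between consecutive points $\theta_i$. Its values at $\theta_1,\ldots,\theta_8$ are
\[ \tfrac3{64},\ \tfrac1{24},\ \tfrac{29}{600},\ \tfrac{17}{240},\ \tfrac{11}{120},\ \tfrac{31}{320},\ \tfrac{11}{100},\ \tfrac3{20}, \]
and its maximum is $113/720$. Thus $0\le\delta_1\le1/6$. Write $L=2/y$. Almost everywhere $m=\lfloor L\rfloor+\mathbf 1_{\alpha<\{L\}}$, and
\begin{equation}\label{discrepancy}
\int_0^{\{L\}}\Bigl(X_0-\frac{36}y\Bigr)\dd\alpha=-\int_{\{L\}}^1\Bigl(X_0-\frac{36}y\Bigr)\dd\alpha=2\delta_1(L)\ge0.
\end{equation}

The means of $m$, $E$ and $X$ are $2/y$, $220/(3y)$ and $110/(3y)$. Expanding the squares in $\nu$, we find for $y\le1$ that
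\begin{equation}\label{phi}
\begin{split}
\varphi(y)=\frac Ay-\frac{185}6&+\frac y2\Bigl(\frac18\Var X+\frac14\Cov(E,X)-\frac38\Var E\Bigr)\\
&+\mathbf 1_{y>3/4}\Bigl(-\frac{3y}{16}\Bigl(1+\frac6y\Bigr)^2+5y\int_{m=2}(E-X-17)\dd\alpha\Bigr).
\end{split}
\end{equation}

By \eqref{discrepancy}, $\Cov(m_1,X_0)\ge0$. The function $m_{14/15}$ is a constant plus the indicator of an arc modulo $1$, so $\Cov(m_{14/15},X_0)\ge-1/3$. Discarding $\Var X$, we see that the integral over $(0,1)$ of the third term in \eqref{phi} is at least
\begin{multline*}
-\tfrac38\bigl(324K(1,1)+720K(\tfrac{14}{15},1)+400K(\tfrac{14}{15},\tfrac{14}{15})\bigr)\\
+\tfrac92\bigl(K(1,\tfrac43)-K(1,1)\bigr)+5\bigl(K(\tfrac{14}{15},\tfrac43)-K(\tfrac{14}{15},1)\bigr)-\tfrac5{12}>-14.922.
\end{multline*}
Next,
\[ \int_{3/4}^1\frac{3y}{16}\Bigl(1+\frac6y\Bigr)^2\dd y=\frac3{16}\Bigl(\frac{103}{32}+36\log\frac43\Bigr)<2.546. \]
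For $3/4<y<1$, use the measure $\frac y2\dd\alpha$. The set $m=2$ has measure $3y/2-1$. On it $E=76$, except on a subset of measure $(2y-29/15)_+$ where $E=56$. The integral of $X-X_0$ over all $\alpha$ is $1/3$. By \eqref{discrepancy}, the last term in \eqref{phi} therefore contributes at least
\[ 590\cdot\frac5{64}-360\Bigl(\frac38-\log\frac43\Bigr)-\frac{10}{12}-\frac{200}{900}>13.603. \]
Altogether,
\begin{equation}\label{part1}
\int_0^1\Bigl(\varphi(y)-\frac Ay\Bigr)\dd y>-34.699.
\end{equation}

\subsection*{The constant $C_1$: the range $y>1$}
Here
\[ \nu\ge-ee'\mathbf 1_{m=2}+(4X_0-60)\mathbf 1_{m=2}+f(X_0)-m\mathbf 1_{X\ge4}+(X-X_0)\lfloor X_0/3\rfloor. \]
We integrate these five terms in turn against $\frac y2\dd\alpha\dd y$.

The first term counts pairs of poles at distance $y$. It gives
\[ -\tfrac14\bigl(324+720(\tfrac{14}{15})^2+400(\tfrac{13}{15})^2\bigr)>-312.912. \]

By \eqref{discrepancy}, the second gives at least
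\[ \int_1^2\Bigl(1-\frac y2\Bigr)\Bigl(\frac{144}y-60\Bigr)\dd y=144\log2-87>12.813. \]

For the third, $(X_0-3j)_+$ is the number of segments $[\theta_i,\theta_{i+3j}]$ contained in $[-\alpha,L-\alpha]$. Put $\ell_{ij}=\theta_{i+3j}-\theta_i$. The contribution is
\[ \sum_{j=1}^{11}\sum_{i=1}^{18}\int_1^\infty\Bigl(1-\frac{y\ell_{ij}}2\Bigr)_+\dd y=\sum_{j=1}^{11}\Bigl(\sum_{i=1}^{18}\frac1{\ell_{ij}}-18+\frac{3j}4\Bigr). \]
By \eqref{theta}, the numbers $120\ell_{i1}$ are $15,18,20,21,24,27$ with multiplicities $4,2,6,2,2,2$. The numbers $120\ell_{i2}$ are $30,33,39,40,45,48$ with multiplicities $2,2,2,6,4,2$. The corresponding sums $\sum_i1/\ell_{ij}$ exceed $111.6507$ and $55.0932$. For $j\ge3$, convexity gives $\sum_i1/\ell_{ij}\ge108/j$. So the third term gives more than $182.390$.

For the fourth, $\frac y2\int m\mathbf 1_{X\ge4}\dd\alpha\le\min\{1,(2-y/8)_+\}$, because $\theta_1=1/8$. This term gives at least $-11$.

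The fifth comes from the integers $\pm zn$ with $1<z\le4/3$. The class of such an integer has $X_0=h((z+1)/y)-h((z-1)/y)$. Using $\lfloor(r-s)/3\rfloor\ge\lfloor r/3\rfloor-\lceil s/3\rceil$ and integrating in $y$, we get at least
\begin{align*}
&\int_1^{4/3}\Bigl(\sum_{j=1}^{12}\Bigl(\frac{z+1}{\theta_{3j}}-1\Bigr)-(8z-9)_+-(4z-5)_+\Bigr)\dd z\\
&\qquad=\frac{13}{18}\sum_{j=1}^{12}\frac1{\theta_{3j}}-4-\frac3{16}>7.801,
\end{align*}
since $\sum_{j\le12}1/\theta_{3j}=16.5998\ldots$.

Adding the five bounds gives $\int_1^\infty\varphi>-120.908$. Finally,
\[ -\gamma A-584\log2-138\log3-105\log5=335.6188\ldots-725.3974\ldots>-389.779. \]
Together with \eqref{part1}, this yields $C_1>-389.779-34.699-120.908>-545.39$, as required.

\end{document}
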